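\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\title{Claw-Free Graphs Are Asymptotically Chromatic-Choosable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A graph is {\em claw-free} if it has no induced $K_{1,3}$. Write $\chi(G)$ for the chromatic number of $G$ and $\chi_\ell(G)$ for its list chromatic number. Gravier and Maffray conjectured in 1997 that $\chi_\ell(G)=\chi(G)$ for every claw-free graph $G$. The case of line graphs is the List Coloring Conjecture. We prove their conjecture asymptotically: every claw-free graph satisfies $\chi_\ell(G)\le(1+o(1))\chi(G)$ as $\chi(G)\to\infty$. This extends Kahn's asymptotic solution of the List Coloring Conjecture from line graphs to all claw-free graphs. Moreover, the conclusion holds for the graphs with no induced copy of $F$ if and only if $F$ is an induced subgraph of the claw.
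\end{abstract}

\section{Introduction}

All graphs are finite, and are simple unless they are called multigraphs. The {\em chromatic number} $\chi(G)$ is the smallest number of independent sets that cover $V(G)$. Suppose that each vertex $v$ has a set $L(v)$ of colors, called its {\em list}. An {\em $L$-coloring} selects one color from each list so that the two ends of every edge are colored differently. The graph $G$ is {\em $k$-choosable} if an $L$-coloring exists whenever all lists have at least $k$ colors, and the {\em list chromatic number} $\chi_\ell(G)$ is the smallest such integer $k$. We write $\alpha(G)$, $\omega(G)$ and $\Delta(G)$ for the independence number, the clique number and the maximum degree.

One always has $\chi_\ell(G)\ge\chi(G)$, and $G$ is {\em chromatic-choosable} when equality holds. Several large classes of graphs have been conjectured to have this property. The best known is the class of line graphs (see \cite{JT} for the history).

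\begin{conjecture}\label{LCC}
{\rm\bf (List Coloring Conjecture)} The line graph of every loopless multigraph is chromatic-choosable.
\end{conjecture}

Galvin \cite{Galvin} proved this for bipartite multigraphs. Kahn proved that line graphs satisfy $\chi_\ell\le(1+o(1))\chi$, first for simple graphs \cite{Kahn96} and then for multigraphs \cite{Kahn00}.

Two related conjectures have turned out to be false. Kim and Park \cite{KP} refuted the List Square Coloring Conjecture of Kostochka and Woodall by realizing certain complete multipartite graphs as squares. In fact the ratio $\chi_\ell/\chi$ is unbounded on squares, and on $k$th powers for each fixed $k$ \cite{KPRY}. Recently Noel \cite{Noel} gave a counterexample to the List Total Coloring Conjecture.

The squares in \cite{KP} contain many induced copies of the {\em claw} $K_{1,3}$, whereas line graphs contain none. Gravier and Maffray \cite{GM97,GM98} proposed that the absence of claws is all that Conjecture~\ref{LCC} requires.

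\begin{conjecture}\label{GM}
{\rm\bf (Gravier--Maffray Conjecture)} Every claw-free graph is chromatic-choosable.
\end{conjecture}

Apart from results on line graphs, the known cases include graphs with $\alpha\le2$ \cite{GM98}, powers of cycles \cite{PW}, and claw-free perfect graphs with $\omega\le4$ \cite{GMP}. The general upper bounds are far from the conjecture. A vertex of a claw-free graph has at most two neighbors in each color class, so $\Delta\le2\chi-2$ and $\chi_\ell\le2\chi-1$. Chudnovsky and Seymour \cite{CS6} proved that $\chi_\ell\le2\omega$ for connected claw-free graphs with $\alpha\ge3$. Even the list version of Reed's conjecture, $\chi_\ell\le\lceil(\Delta+1+\omega)/2\rceil$, would only reduce the factor $2$ to $3/2$.

\medskip

In this paper we show that Conjecture~\ref{GM} is asymptotically true. For every $\varepsilon>0$ there is $k_0$ such that
\[
\chi_\ell(G)\le(1+\varepsilon)\chi(G)\quad\mbox{for every claw-free graph $G$ with }\chi(G)\ge k_0
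\]
(Theorem~\ref{main}). There is no restriction on the number of vertices. To our knowledge this is new even for claw-free perfect graphs. We also show that the only graphs which can replace the claw in this statement are its induced subgraphs (Theorem~\ref{dichotomy}). The exact Conjectures~\ref{LCC} and~\ref{GM} are not settled here.

Kahn's argument compares $\chi_\ell$ with the fractional chromatic number, and this comparison fails for claw-free graphs. The join of $r$ copies of $C_5$ is claw-free, has chromatic number $3r$, and has fractional chromatic number $5r/2$. We therefore start from an actual coloring and apply Ramsey's theorem to its {\em color classes}. The key observation is that a homogeneous family of color classes induces a disjoint union of powers of paths and cycles.

\medskip

In Section~2 we use this observation to treat graphs of bounded independence number. In Section~3 we collect what is needed about the structure of claw-free graphs and about random matchings. In Section~4 we construct random sublists which split the general problem into pieces of bounded independence number and one hypergraph matching problem.

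Several tools are taken from earlier work. Distributing colors at random among the parts of a graph is as in Alon \cite{Alon92}. Replacing the pieces of a claw-free graph by edges of a multigraph was used for ordinary coloring by King and Reed \cite{KR13}. Choosing a hard-core random matching for each color, and combining its decay of correlations with the Local Lemma, is due to Kahn \cite{Kahn00}; see also \cite{HHMR}.

\section{Bounded independence number}

Let $[n]=\{1,\ldots,n\}$. We use Chernoff's bound in the following form. If $Y$ is a sum of independent $0$--$1$ variables and $0<\eta<1$, then $\Pr(Y<(1-\eta)\mu)\le e^{-\eta^2\mu/3}$ for $0\le\mu\le\mathbb EY$, and $\Pr(Y>(1+\eta)\mu)\le e^{-\eta^2\mu/3}$ for $\mu\ge\mathbb EY$.

The {\em $p$th power} of a graph joins any two vertices at distance at most $p$.

\begin{theorem}\label{cycles}{\rm (Prowse and Woodall \cite{PW})}
Every power of a cycle is chromatic-choosable.
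\end{theorem}

For $r,t\ge2$, the $(t-1)$th power of $C_{rt}$ is properly colored by the residues modulo $t$, so it is $t$-choosable. The $(t-1)$th power of a path is $t$-choosable by greedy coloring.

\begin{lemma}\label{ramsey}
For all integers $s\ge2$ and $t>s$ there is an integer $N$ with the following property. Let $G$ be claw-free with $\alpha(G)\le s$. Among any $N$ pairwise disjoint independent sets of $G$, possibly empty, there are $t$ whose union induces a $t$-choosable graph.
\end{lemma}

\begin{proof}
Call the sets $I_1,\ldots,I_N$, and name the vertices of $I_i$ as $v_{p,i}$ for $p\in[\,|I_i|\,]$. Label each pair $i<j$ by $|I_i|$, $|I_j|$ and the set $\{(p,q):v_{p,i}v_{q,j}\in E(G)\}$. The number of labels is bounded in terms of $s$. By Ramsey's theorem, if $N$ is large then there are $t$ indices all of whose pairs have the same label. Renumber them $1,\ldots,t$ in order. As $t\ge3$, the corresponding sets have a common size $n$, and there is $P\subseteq[n]^2$ such that for $i<j$,
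\[
v_{p,i}v_{q,j}\in E(G)\iff(p,q)\in P.
\]
Since $t>\alpha(G)$, the set $\{v_{p,1},\ldots,v_{p,t}\}$ is not independent. Thus $(p,p)\in P$ for every $p$, and this set is a clique.

Write $p\to q$ if $(p,q)\in P$ and $p\ne q$. If $p\to q$ and $p\to q'$ with $q\ne q'$, then $v_{p,1}$ is the center of a claw with leaves $v_{p,2},v_{q,2},v_{q',2}$. If $q\to p$ and $q'\to p$ with $q\neq q'$, then $v_{p,2}$ is the center of a claw with leaves $v_{p,1},v_{q,1},v_{q',1}$. Hence the digraph $\to$ is a disjoint union of directed paths and directed cycles, where cycles of length two are allowed. Vertices belonging to different components are nonadjacent in $G$.

Consider a component $p_r\to p_{r-1}\to\cdots\to p_1$, with the additional arc $p_1\to p_r$ if it is a cycle. Put $v_{p_b,i}$ in position $(b-1)t+i$ of a path, respectively a cycle, on $rt$ vertices. The vertex $v_{p_{b+1},i}$ lies $t+i-j$ steps after $v_{p_b,j}$, and this number is less than $t$ exactly when $i<j$. So these $rt$ vertices induce the $(t-1)$th power of the path or cycle, which is $t$-choosable.
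\end{proof}

\begin{lemma}\label{bounded}
For every integer $s\ge2$ and every $\varepsilon\in(0,1)$ there is $m_0$ with the following property. If $m\ge m_0$, the graph $G$ is claw-free with $\alpha(G)\le s$ and $\chi(G)\le m$, and $|L(v)|\ge(1+\varepsilon)m$ for all $v$, then $G$ has an $L$-coloring.
\end{lemma}

\begin{proof}
Choose $t>s$ so large that a binomial variable with mean at least $(1+\varepsilon/2)t$ is less than $t$ with probability at most $\varepsilon/(20s)$. Let $N$ be given by Lemma~\ref{ramsey}. Partition $V(G)$ into $m$ independent sets, and note that $|V(G)|\le sm$. Applying Lemma~\ref{ramsey} repeatedly, we obtain disjoint sets $V_1,\ldots,V_b$ with $b\le m/t$, each inducing a $t$-choosable graph, which cover all but at most $sN$ vertices.

Distribute the colors independently among disjoint sets $P_0,P_1,\ldots,P_b$. For each $j\ge1$ a color goes to $P_j$ with probability
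\[
\frac{1+\varepsilon/2}{1+\varepsilon}\cdot\frac tm,
\]
and it goes to $P_0$ with the remaining probability, which is at least $\varepsilon/(2+2\varepsilon)$. Say that $v\in V_j$ {\em fails} if $|L(v)\cap P_j|<t$. The expected number of failing vertices is at most $\varepsilon m/20$, so with probability at least $1/2$ at most $\varepsilon m/10$ vertices fail. Also $|L(v)\cap P_0|$ has mean at least $\varepsilon m/2$. By Chernoff's bound and a union bound, with probability tending to $1$ as $m\to\infty$ it is at least $\varepsilon m/4$ for every $v$.

Fix an outcome with both properties. For each $j\geq 1$, color the vertices of $V_j$ that do not fail with colors of $P_j$. At most $\varepsilon m/10+sN\le\varepsilon m/4$ vertices remain, and they can be given distinct colors of $P_0$ from their lists.
\end{proof}

\section{Strips and matchings}

A {\em strip decomposition} of $G$ consists of a partition of $V(G)$ into {\em strips} and an indexed family of possibly empty cliques $Q_h$, called {\em hubs}. We also refer to the index $h$ as a hub. Each strip is {\em attached} to two distinct hubs, and we require that
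\begin{itemize}
\item a strip is disjoint from every hub to which it is not attached, and
\item two adjacent vertices in different strips lie in a common hub.
\end{itemize}

A {\em fuzzy circular interval graph} admits a map $\varphi$ from its vertices to a circle, and a family of closed arcs, with the following properties. Distinct vertices with the same image are adjacent. If adjacent vertices have different images, then these lie in a common arc of the family. If the images of two distinct vertices lie in an arc of the family, and at least one lies in its interior, then the vertices are adjacent. These properties pass to induced subgraphs, and they are all that we use.

We need the following weak form of the structure theorem for claw-free graphs. It is obtained by applying that theorem to each component, regarding an undecomposed component as one strip, and adding empty hubs where a strip has fewer than two. A formulation in terms of the independence number is given in \cite{HML}.

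\begin{theorem}\label{structure}{\rm (Chudnovsky and Seymour \cite{CS5})}
There is an absolute constant $\alpha_0$ such that every claw-free graph $G$ has a strip decomposition in which each strip $S$ satisfies one of the following.
\begin{itemize}
\item[\rm(1)] $S$ consists of one vertex, which lies in both hubs of $S$.
\item[\rm(2)] No vertex of $S$ lies in both hubs of $S$, and either $\alpha(G[S])\le\alpha_0$ or $G[S]$ is a fuzzy circular interval graph.
\end{itemize}
\end{theorem}

\begin{lemma}\label{levels}
There is an absolute constant $a\ge2$ such that every claw-free graph $G$ has a strip decomposition and a {\em level function} $f:V(G)\to\{0,1,2,\ldots\}$ with the following properties.
\begin{itemize}
\item[\rm(1)] Every vertex in a hub has level $0$, and $|f(u)-f(v)|\le1$ for every edge $uv$.
\item[\rm(2)] The vertices of one strip at one level induce a graph with independence number at most $a$.
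\item[\rm(3)] For distinct hubs $h,h'$, the set $Q_h\cap Q_{h'}$ meets at most one strip.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with a claim.

\begin{claim}\label{layer}
In a connected claw-free fuzzy circular interval graph, there are no five independent vertices at the same distance from a vertex $r$.
\end{claim}

\begin{proof}
Suppose that $x_1,\ldots,x_5$ are independent and at distance $j$ from $r$. Then $j\ge2$, as there is no claw. So $r,x_1,\ldots,x_5$ have distinct images, and we may assume that they occur in this cyclic order. Let $P$ be a shortest path from $r$ to $x_3$. For each edge $yz$ of $P$ with $\varphi(y)\ne\varphi(z)$, take the subarc from $\varphi(y)$ to $\varphi(z)$ of an arc of the family. Every vertex mapped into this subarc is equal or adjacent to $y$ or $z$.

The union of these subarcs is connected and contains $\varphi(r)$ and $\varphi(x_3)$. By symmetry we may assume that it contains $\varphi(x_1)$ and $\varphi(x_2)$. Thus each of $x_1,x_2$ is equal or adjacent to a vertex of $P$. That vertex is at distance at least $j-1$ from $r$ and is not $x_3$, so it is the predecessor of $x_3$ on $P$. This predecessor is adjacent to $x_1,x_2,x_3$, which gives a claw.
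\end{proof}

Take the decomposition of Theorem~\ref{structure}. For each pair of hubs, merge all strips of the first kind attached to that pair into one strip, which is a clique. Then (3) holds.

Let $a_0=\max\{4,\alpha_0\}$. Each strip $S$ has an integer-valued function $g$ which changes by at most $1$ along edges of $G[S]$ and whose fibers have independence number at most $a_0$. Indeed, if $\alpha(G[S])\le a_0$ then $g$ can be constant. Otherwise we use the distance from a root in each component of $G[S]$, shifted so that different components have disjoint ranges, and apply Claim~\ref{layer}.

Let $Z$ be the set of values of $g$ on the vertices of $S$ that lie in hubs, or $Z=\{0\}$ if there are no such vertices. Hubs are cliques, so $|Z|\le4$. For $v\in S$ put $f(v)=\min_{z\in Z}|g(v)-z|$. Each level of $S$ is a union of at most eight fibers of $g$, so (2) holds with $a=8a_0$. An edge between different strips has both ends at level $0$, and (1) follows.
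\end{proof}

Next, let $H$ be a loopless multigraph with a positive {\em activity} $\lambda_e$ on each edge. For $F\subseteq E(H)$, the {\em hard-core distribution on $F$} chooses a matching $M\subseteq F$ with probability proportional to $\prod_{e\in M}\lambda_e$. Let $\mu_F(e)$ be the probability that $e\in M$. If we condition on $M\cap F'$ for some $F'\subseteq F$, then the rest of $M$ has the hard-core distribution on those edges of $F\setminus F'$ that meet no edge of $M\cap F'$.

The {\em matching polytope} ${\rm MP}(H)$ is the convex hull of the incidence vectors of the matchings of $H$. In the next theorem, the existence of the activities is due to Lee and to Rabinovich, Sinclair and Wigderson, and the upper bound is due to Kahn and Kayll.

\begin{theorem}\label{hardcore}{\rm (\cite{KK}; see also \cite{Kahn00,HHMR})}
For every $\delta\in(0,1)$ there is $\Lambda$ such that the following holds. If $H$ is a loopless multigraph and $x\in(1-\delta){\rm MP}(H)$ has positive coordinates, then there are activities with $\mu_{E(H)}(e)=x_e$ and $\lambda_e\le\Lambda x_e$ for every edge $e$.
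\end{theorem}

Let $B_r(e)$ be the set of edges of $H$ that have an end at distance less than $r$ from an end of $e$. The following decay of correlations is well known (see \cite{KK,BGKNT}). We give the short proof in the form that we need.

\begin{lemma}\label{decay}
Suppose that the activities at each vertex of $H$ sum to at most $\Lambda$, and put $\theta=\Lambda/(1+\Lambda)$. If $e\in F\cap F'$ and $F\cap B_r(e)=F'\cap B_r(e)$, then
\[
|\log\mu_F(e)-\log\mu_{F'}(e)|\le2\theta^r\log(1+\Lambda).
\]
\end{lemma}

\begin{proof}
Let $p(F,v)$ be the probability that $v$ is uncovered under the hard-core distribution on $F$, and let $F-v$ be the set of edges of $F$ not incident with $v$. Then
\[
\frac1{p(F,v)}=1+\sum_{e'=vu\in F}\lambda_{e'}\,p(F-v,u).
\]
In particular, $1/(1+\Lambda)\le p(F,v)\le1$. On the region where all $z_{e'}\le0$, the partial derivatives of $\log(1+\sum\lambda_{e'}\exp z_{e'})$ are nonnegative and sum to at most $\theta$. By induction on $r$, if $F$ and $F'$ agree on all edges with an end at distance less than $r$ from $v$, then
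\[
|\log p(F,v)-\log p(F',v)|\le\theta^r\log(1+\Lambda).
\]
The lemma follows, since $\mu_F(e)=\lambda_e\,p(F,u)\,p(F-u,v)$ for $e=uv$.
\end{proof}

We use two more known results. The first is a form of Kahn's theorem \cite{Kahn96} in which the degrees are counted separately for each color. It is a special case of the bipartite matching theorem of Delcourt and Postle, with no forbidden configurations.

\begin{theorem}\label{matching}{\rm (\cite{DP})}
For every $\delta>0$ and all sufficiently large $D$ the following holds. Let $\mathcal H$ be a hypergraph with edges of size two or three whose vertex set is partitioned into $A$ and $B$. Suppose that every edge has exactly one vertex in $A$, and any two vertices lie in at most one common edge. If all degrees in $A$ are at least $(1+\delta)D$ and all degrees in $B$ are at most $D$, then $\mathcal H$ has a matching that covers $A$.
\end{theorem}

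\begin{theorem}\label{LLL}{\rm (Lopsided Local Lemma \cite{ES})}
Let a finite family of events be the vertex set of a graph of maximum degree at most $D$, where $D\ge1$. Suppose that each event has probability at most $1/(4D)$ conditional on the non-occurrence of any set of other events not adjacent to it. Then with positive probability none of the events occurs.
\end{theorem}

\section{Construction}

Fix $\varepsilon,\zeta\in(0,1)$, and let $k$ be a sufficiently large integer. All asymptotic notation refers to $k\to\infty$ with $\varepsilon,\zeta$ fixed, and is uniform over graphs and lists. Put
\[
\delta=\varepsilon/10,\quad q=\lceil12/\zeta\rceil,\quad W=\lceil q/\delta\rceil,\quad d=k^{1/4},\quad R=\lceil\log k\rceil.
\]
Let $G$ be a claw-free graph whose vertex set is partitioned into independent sets $I_1,\ldots,I_k$, possibly empty. Let every list $L(v)$ have size $\lceil(1+\varepsilon)k\rceil\le2k$. Take a strip decomposition and a level function $f$ from Lemma~\ref{levels}. A hub has at most $k$ vertices, and a level of a strip has at most $ak$ vertices. Our first aim is to color all of $G$ except for a set that is sparse in every neighborhood.

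\medskip

Let $S$ be a strip. The {\em type} of $i\in[k]$ in $S$ is the set of hubs that meet $I_i\cap S$. Partition $[k]$ into at most $4q$ {\em groups} of $S$, putting two indices together if they have the same type in $S$ and the same residue modulo $q$. A group is {\em heavy} if it has at least $\sqrt k$ indices, and {\em light} otherwise. The group of a vertex $v\in I_i\cap S$ is the group of $S$ containing $i$. Let $X=X_1\cup X_2$, where
\begin{eqnarray*}
X_1&=&\textstyle\bigcup_{i\in[k]}\{v\in I_i: f(v)\equiv i\pmod q\},\\
X_2&=&\{v:\mbox{$v$ lies in no hub and its group is light}\}.
\end{eqnarray*}

\begin{lemma}\label{sparse}
Every vertex has at most $\zeta k$ neighbors in $X$.
\end{lemma}

\begin{proof}
A vertex $v$ has at most two neighbors in each $I_i$. The levels of its neighbors take at most three values, so at most $6\lceil k/q\rceil$ of them are in $X_1$. Its neighbors in $X_2$ lie in its own strip, so there are at most $8q\sqrt k$ of them. The total is at most $\zeta k/2+o(k)$.
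\end{proof}

A vertex outside $X$ whose group is light is called a {\em light vertex}. It lies in one or two hubs. The other vertices outside $X$ are partitioned as follows. Let $\Gamma$ be a heavy group of $S$ with residue $\rho$. Let $J$ be a maximal interval of nonnegative integers none of which is congruent to $\rho$ modulo $q$. The set
\[
\{v\in S: f(v)\in J\mbox{ and }v\in I_i\mbox{ for some }i\in\Gamma\},
\]
if nonempty, is the {\em block} with strip $S$, group $\Gamma$ and interval $J$. Every such block $Y$ satisfies
\begin{equation}\label{block}
\alpha(G[Y])\le aq,\qquad\chi(G[Y])\le|\Gamma|,\qquad|\Gamma|\ge\sqrt k.
\end{equation}

We now define a multigraph $H$. Its vertices are the hubs, together with a new vertex $w_S$ for each strip $S$. For each strip $S$ and each index $i$ of nonempty type in $S$, it has an edge $e(S,i)$. This edge joins $h$ and $h'$ if the type is $\{h,h'\}$ with $h\ne h'$, and it joins $h$ and $w_S$ if the type is $\{h\}$. We call it an {\em edge of $S$}, and call it heavy or light according to the group of $i$. For a light vertex $v\in I_i\cap S$ we write $e(v)=e(S,i)$. Any two edges of $S$ share an end, and at most $4q\sqrt k$ of them are light.

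Each hub contains at most one vertex of $I_i$. Hence, for fixed $i$, the edges $e(S,i)$ form a matching. It follows that $H$ has maximum degree at most $k$, and that the constant vector $1/k$ lies in ${\rm MP}(H)$. By Theorem~\ref{hardcore} we can fix activities such that
\begin{equation}\label{marginals}
\mu_{E(H)}(e)=\frac{1-\delta}k\quad\mbox{and}\quad\lambda_e\le\frac\Lambda k\quad\mbox{for all }e\in E(H),
\end{equation}
where $\Lambda$ depends only on $\delta$. Lemma~\ref{decay} applies to these activities, and for $r=R$ its bound is $o(1)$.

A {\em window} of a strip is an interval of levels $\{jW+1,\ldots,(j+1)W\}$ with $j\ge0$. Windows of different strips are regarded as distinct.

\begin{construction}\label{construction}\rm
For each color $c$, independently, make the following choices.
\begin{itemize}
\item[(1)] Choose a matching $M_c$ from the hard-core distribution on $E(H)$.
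\item[(2)] For each strip $S$, choose a uniformly random index of empty type in $S$, if there is one.
\item[(3)] In each window of each strip, choose a uniformly random level, called a {\em break}, and give it a uniformly random {\em label} in $[k]$.
\item[(4)] For each light edge $e$, choose $U(e,c)$ uniformly from $[0,1]$.
\end{itemize}
These choices are mutually independent.

The {\em initial index} of $S$ for $c$ is $i$ if $e(S,i)\in M_c$. If $M_c$ contains no edge of $S$, it is the index chosen in (2), and it is undefined if none was chosen. Consider a block with strip $S$, group $\Gamma$ and interval $J$, where $J$ contains no break of $S$ for $c$. Its {\em leader} is the label of the highest break below $J$, or the initial index of $S$ if there is no break below $J$. The block {\em receives} $c$ if $J$ contains no break and the leader belongs to $\Gamma$.

Let $F_c$ be the set of light edges that meet no heavy edge of $M_c$. For a light edge $e$, put
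\[
y(e,c)=\begin{cases}\mu_{F_c\cap B_R(e)}(e)&\mbox{if }e\in F_c,\\0&\mbox{otherwise.}\end{cases}
\]
Say that $c$ is {\em offered} to $e$ if $U(e,c)<d\,y(e,c)$.

Define sublists $L'(v)\subseteq L(v)$ for $v\notin X$ as follows. Let $S$ be the strip of $v$ and let $c\in L(v)$.
\begin{itemize}
\item If $v$ is light, then $c\in L'(v)$ when $c$ is offered to $e(v)$ and to no other light edge of $S$.
\item If $v$ lies in a block and $f(v)\le1$, then $c\in L'(v)$ when the block receives $c$ and $c$ is offered to no light edge of $S$.
\item If $v$ lies in a block and $f(v)\ge2$, then $c\in L'(v)$ when the block receives $c$.
\end{itemize}
\end{construction}

The number $y(e,c)$ is determined by $M_c\cap B_{R+1}(e)$. By Lemma~\ref{decay} it equals $(1+o(1))\mu_{F_c}(e)$ for $e\in F_c$. Consequently, for every outcome and every hub $h$,
\begin{equation}\label{ybounds}
y(e,c)\le\lambda_e\le\frac\Lambda k\qquad\mbox{and}\qquad\sum_{e\ni h,\ e\text{ light}}y(e,c)\le1+o(1).
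\end{equation}

\begin{lemma}\label{disjoint}
Let $u,v\notin X$ be adjacent, and suppose that $L'(u)\cap L'(v)\ne\emptyset$. Then either $u$ and $v$ lie in the same block, or they are light vertices in different strips and lie in a common hub.
\end{lemma}

\begin{proof}
Let $c\in L'(u)\cap L'(v)$.

First suppose that $u$ and $v$ lie in the same strip. If both are light, then $e(u)\ne e(v)$ because $u$ and $v$ are adjacent, and $c$ is offered to both edges. This contradicts the definition of $L'$. If exactly one is light, then the other has level at most $1$, which again contradicts that definition. So both lie in blocks that receive $c$. The levels of $u$ and $v$ differ by at most $1$, so the union of the intervals of these blocks is an interval without a break. Hence the blocks have the same leader, and therefore the same group. By maximality their intervals coincide, and so the blocks are equal.

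Now suppose that $u$ and $v$ lie in different strips. Then they lie in a common hub $h$. Suppose that $u$ is in a block with strip $S$ and group $\Gamma$. Its interval contains $0$, so its leader is the initial index $i$ of $S$, and $i\in\Gamma$. The type of $\Gamma$ contains $h$. Therefore $e(S,i)$ is a heavy edge of $M_c$ incident with $h$. If $v$ is in a block too, then in the same way $M_c$ has a second edge at $h$, which is impossible. If $v$ is light, then $e(v)$ is incident with $h$, so $e(v)\notin F_c$ and $c$ is not offered to $e(v)$. This is also impossible. Thus $u$ is light, and by symmetry so is $v$.
\end{proof}

For $v\notin X$, let $m(v)=d$ if $v$ is light, and let $m(v)$ be the size of the group of $v$ otherwise. We will show that all the sublists can be made somewhat longer than $m(v)$ at once.

For this purpose we assign the random variables to {\em sites}, which are the edges of $H$ and the windows. An edge $e$ carries, for all $c$, the indicator of $e\in M_c$ and, if $e$ is light, the variable $U(e,c)$. A window carries its breaks and labels for all colors. The first window of a strip also carries the choices made in (2). For a strip $S$, let $E_S$ be the union of the sets $B_{R+1}(e)$ over the edges $e$ of $S$.

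The {\em scope} of a vertex $v\in S\setminus X$ consists of the windows of $S$ containing a level within $3W$ of $f(v)$, together with $E_S$ if $f(v)\le W$. The variables in the scope determine $L'(v)$. Indeed, the interval of a block has fewer than $q\le W$ levels. Moreover, if $f(v)>W$ then for each color there is a break among the $2W$ levels below $f(v)$, so the initial index plays no role.

\begin{lemma}\label{probability}
Let $v\notin X$ and $c\in L(v)$. Conditional on any values of the variables outside the scope of $v$,
\[
\Pr(c\in L'(v))\ge(1-2\delta)\,m(v)/k.
\]
\end{lemma}

\begin{proof}
All probabilities in this proof are conditional as in the statement. Let $S$ be the strip of $v$. If $v$ lies in a block, then its interval contains a break with probability at most $q/W\le\delta$. If also $f(v)>W$, then given the positions of the breaks the leader is uniform in $[k]$, and the bound follows. So assume that $f(v)\le W$.

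Let $F$ be the set of edges of $E_S$ that meet no edge of the given set $M_c\setminus E_S$. Then $M_c\cap E_S$ has the hard-core distribution on $F$. If $e$ is an edge of $S$, then every edge meeting an edge of $B_R(e)$ belongs to $B_{R+1}(e)\subseteq E_S$, so $B_R(e)\subseteq F$. By Lemma~\ref{decay} and (\ref{marginals}),
\begin{equation}\label{conditional}
\Pr(e\in M_c)=(1-\delta+o(1))/k\quad\mbox{for every edge $e$ of $S$.}
\end{equation}
Also, by (\ref{ybounds}), given the choices (1)--(3) the probability that $c$ is offered to some light edge of $S$ is at most
\begin{equation}\label{rare}
4q\sqrt k\cdot d\Lambda/k=o(1).
\end{equation}

First let $v$ lie in a block with group $\Gamma$. If the type of $\Gamma$ is nonempty, then by (\ref{conditional}) the initial index lies in $\Gamma$ with probability $(1-\delta+o(1))|\Gamma|/k$. Suppose that the type is empty, and let $k'$ be the number of indices of empty type in $S$. The strip has $k-k'$ edges, so by (\ref{conditional}) the matching $M_c$ contains none of them with probability at least $k'/k$. Thus the initial index lies in $\Gamma$ with probability at least $|\Gamma|/k$. The label of a break lies in $\Gamma$ with probability $|\Gamma|/k$. The positions of the breaks are independent of the labels and of the initial index. Together with (\ref{rare}), this gives
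\[
\Pr(c\in L'(v))\ge\big((1-\delta)^2-o(1)\big)|\Gamma|/k\ge(1-2\delta)|\Gamma|/k.
\]

Next let $v$ be light, and put $e=e(v)$. Condition additionally on the set of heavy edges of $M_c$, which determines $F_c$. The light edges of $M_c\cap E_S$ now have the hard-core distribution on $F\cap F_c$. This set agrees with $F_c\cap B_R(e)$ on $B_R(e)$. By Lemma~\ref{decay}, the probability that $e\in M_c$ is now $(1+o(1))y(e,c)$; both quantities are zero if $e\notin F_c$. Averaging over the heavy edges and using (\ref{conditional}), we obtain
\[
\mathbb E\,y(e,c)=(1-\delta+o(1))/k.
\]
Given $M_c$, the offers to different edges are independent. Hence (\ref{rare}) yields
\[
\Pr(c\in L'(v))\ge(1-o(1))\,d\,\mathbb E\,y(e,c)\ge(1-2\delta)d/k.\qedhere
\]
\end{proof}

\begin{lemma}\label{outcome}
Some outcome of Construction~\ref{construction} has the following properties.
\begin{itemize}
\item[\rm(1)] $|L'(v)|\ge(1+\varepsilon/2)\,m(v)$ for every $v\notin X$.
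\item[\rm(2)] For every hub $h$ and every color $c$, at most $(1+\delta)d$ light vertices $v\in Q_h$ have $c\in L'(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $v\notin X$, let $\mathcal A_v$ be the event that (1) fails at $v$. Condition on the variables outside the scope of $v$. The choices for different colors remain independent. By Lemma~\ref{probability}, $|L'(v)|$ is a sum of independent $0$--$1$ variables with mean at least
\[
(1+\varepsilon)(1-2\delta)m(v)\ge(1+3\varepsilon/5)m(v).
\]
Since $m(v)\ge d$, the conditional probability of $\mathcal A_v$ is $\exp(-\Omega(d))$.

For a hub $h$, let $\mathcal A_h$ be the event that some color in $\bigcup_{v\in Q_h}L(v)$ is offered to more than $(1+\delta)d$ light edges incident with $h$. Distinct light vertices $v\in Q_h$ have distinct edges $e(v)$, so (2) holds at $h$ unless $\mathcal A_h$ occurs. This event is determined by the sites in $\bigcup_{e\ni h}B_{R+1}(e)$, which we call its scope. Condition on the variables outside this scope and on all the matchings. The offers at $h$ are then independent, and there are at most $2k^2$ relevant colors. By (\ref{ybounds}) and Chernoff's bound, the conditional probability of $\mathcal A_h$ is at most $2k^2\exp(-\Omega(d))$.

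Join two of these events if their scopes intersect. Each set $B_{R+1}(e)$ has $k^{O(R)}$ edges, and $e'\in B_{R+1}(e)$ if and only if $e\in B_{R+1}(e')$. Each strip has at most $k$ edges, and has $O(k)$ vertices in any bounded number of levels. Hence every scope has $k^{O(R)}$ sites, and every site lies in the scope of $k^{O(R)}$ events. So the resulting graph has maximum degree $\exp(O(\log^2k))$. An event not adjacent to a given one is determined by variables outside the scope of the given one. As $d=k^{1/4}$, Theorem~\ref{LLL} applies for large $k$.
\end{proof}

Combining Lemmas~\ref{bounded}, \ref{sparse}, \ref{disjoint} and~\ref{outcome}, we obtain the partial coloring.

\begin{theorem}\label{partial}
Let $\varepsilon,\zeta\in(0,1)$ and let $k$ be sufficiently large. If $G$ is claw-free, $\chi(G)\le k$, and $|L(v)|\ge(1+\varepsilon)k$ for all $v$, then there is $X\subseteq V(G)$ such that $G-X$ has an $L$-coloring and every vertex of $G$ has at most $\zeta k$ neighbors in $X$.
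\end{theorem}

\begin{proof}
Shorten the lists to size $\lceil(1+\varepsilon)k\rceil$. Take $X$ as in Lemma~\ref{sparse} and $L'$ as in Lemma~\ref{outcome}. By (\ref{block}) and Lemma~\ref{bounded}, applied with $s=aq$ and $\varepsilon/2$, every block has an $L'$-coloring.

To color the light vertices, let $A$ be the set of these vertices and let $B$ be the set of pairs $(h,c)$ consisting of a hub and a color. For each $v\in A$ and $c\in L'(v)$, form the hyperedge
\[
\{v\}\cup\{(h,c):v\in Q_h\},
\]
which has size two or three. By Lemma~\ref{outcome}, the degrees in $B$ are at most $D=(1+\delta)d$, and the degrees in $A$ are at least $(1+\varepsilon/2)d\ge(1+\delta)D$.

A pair $v,(h,c)$ lies in at most one hyperedge. Suppose that a pair $(h,c),(h',c)$ lies in two hyperedges. Then two light vertices of $Q_h\cap Q_{h'}$ have $c$ in their sublists. They are adjacent, and they lie in the same strip by (3) of Lemma~\ref{levels}. This contradicts Lemma~\ref{disjoint}.

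Thus Theorem~\ref{matching} gives a matching that covers $A$. It assigns to each light vertex a color from its sublist, so that light vertices in a common hub have different colors. By Lemma~\ref{disjoint}, this assignment and the colorings of the blocks together form a proper coloring of $G-X$.
\end{proof}

It remains to set aside a few colors for $X$. This gives the main theorem.

\begin{theorem}\label{main}
For every $\eta>0$ there is $k_0$ such that every claw-free graph $G$ with $\chi(G)\ge k_0$ satisfies
\[
\chi_\ell(G)\le(1+\eta)\chi(G).
\]
\end{theorem}

\begin{proof}
We may assume that $\eta<1$. Put $\varepsilon=\eta/3$, $\gamma=\varepsilon/20$ and $k=\chi(G)$. For large $k$, it suffices to color $G$ from arbitrary lists $L(v)$ of size $\lceil(1+2\varepsilon)k\rceil$.

Take a strip decomposition and a level function from Lemma~\ref{levels}. A {\em cell} is either a hub or a set $\{v\in S:f(v)\in\{j,j+1\}\}$, where $S$ is a strip and $j\ge0$. Each vertex lies in at most four cells, each cell has at most $2ak$ vertices, and any two adjacent vertices lie in a common cell.

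Mark each color in each cell independently with probability $\gamma$. Let $L_1(v)$ consist of the colors of $L(v)$ that are marked in no cell containing $v$. Let $L_2(v)$ consist of those that are marked in every cell containing $v$. Then $L_1(u)\cap L_2(v)=\emptyset$ whenever $u$ and $v$ are adjacent. Moreover,
\[
\mathbb E|L_1(v)|\ge(1-4\gamma)(1+2\varepsilon)k\ge(1+7\varepsilon/5)k,\qquad\mathbb E|L_2(v)|\ge\gamma^4k.
\]
The event that $|L_1(v)|<(1+\varepsilon)k$ or $|L_2(v)|<\gamma^4k/2$ has probability $\exp(-\Omega(k))$. It is determined by the marks in the cells containing $v$, and these cells contain at most $8ak$ vertices. By Theorem~\ref{LLL}, we can choose the marks so that none of these events occurs.

Apply Theorem~\ref{partial} to $L_1$ with $\zeta=\gamma^4/4$. We obtain an $L_1$-coloring of $G-X$, where $G[X]$ has maximum degree at most $\gamma^4k/4$. Color $G[X]$ greedily from the lists $L_2$. The two colorings together form an $L$-coloring of $G$.
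\end{proof}

Finally, we determine which forbidden induced subgraphs have the same effect as the claw.

\begin{theorem}\label{dichotomy}
For a graph $F$, the following are equivalent.
\begin{itemize}
\item[\rm(1)] The graphs $G$ with no induced copy of $F$ satisfy $\chi_\ell(G)\le(1+o(1))\chi(G)$ as $\chi(G)\to\infty$.
\item[\rm(2)] $F$ is an induced subgraph of $K_{1,3}$.
\end{itemize}
\end{theorem}

\begin{proof}
Theorem~\ref{main} shows that (2) implies (1). Assume (1). The complete $r$-partite graph with parts of size three has list chromatic number $\lceil(4r-1)/3\rceil$, by a theorem of Kierstead \cite{Kierstead}. For large $r$ it must therefore contain $F$ as an induced subgraph. So $F$ is complete multipartite, with parts of size at most three.

There are graphs $G_1$ of girth greater than $|V(F)|$ and arbitrarily large chromatic number. There are also bipartite graphs $G_2$ of girth greater than $|V(F)|$ and arbitrarily large minimum degree. The list chromatic number tends to infinity with the minimum degree \cite{Alon00}, so given $G_1$ we can choose $G_2$ with $\chi_\ell(G_2)\ge2\chi(G_1)$. By (1), when $\chi(G_1)$ is large the disjoint union of $G_1$ and $G_2$ contains $F$. Hence $F$ is a forest. A complete multipartite forest is edgeless or a star, and (2) follows.
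\end{proof}

\begin{remark}\rm
By Theorem~\ref{main}, every upper bound on the chromatic number of claw-free graphs holds asymptotically for the list chromatic number. For example, claw-free perfect graphs satisfy $\chi_\ell=(1+o(1))\omega$. Also, King and Reed \cite{KR15} proved that $\chi\le\lceil(\Delta+1+\omega)/2\rceil$ for claw-free graphs, so the list version of Reed's conjecture holds asymptotically for them. Because of the use of Ramsey's theorem and of Theorem~\ref{hardcore}, our proof gives no useful estimate for the $o(1)$ term.
\end{remark}

\end{document}
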